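\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hel}{\mathcal H}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title[Large eigenvalues on forms of every degree]{Large first eigenvalues of the Laplacian on forms of every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Berger asked whether the first eigenvalue of the Laplacian is bounded above on the metrics of volume one of a closed manifold, and Tanno asked the same question for differential forms. The answer is known to be negative for functions in dimension $n\ge3$, and for $p$-forms when $2\le p\le n-2$. We settle the remaining case of $1$-forms: the first eigenvalue is unbounded on every closed manifold of dimension at least three. In fact, on an orientable manifold the first positive eigenvalues in all degrees can be made large by one and the same metric of volume one. In dimension three, this metric can be chosen invariant under any finite group acting without reflections. The metrics are concentrated on a network of thin wires, which are linked at random so as to make the helicity of every divergence-free field small.
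\end{abstract}

\maketitle

\noindent Mathematics Subject Classification (2020): 58J50, 35P15, 58A14

\noindent Keywords: Hodge Laplacian, eigenvalue, invariant metric, upper bound, helicity

\section{Introduction}

\subsection{Historical background and motivation}

Throughout, $M$ is a closed connected manifold of dimension $n$. Given a Riemannian metric $g$ and a degree $0\le p\le n$, we write $\lambda_{1,p}(g)$ for the first positive eigenvalue of the Hodge Laplacian $d\delta+\delta d$ on $p$-forms. We are interested in the scale-invariant functionals
$$
g\mapsto\lambda_{1,p}(g)\Vol(g)^{2/n}.
$$

On $S^2$, Hersch \cite{H} proved that $\lambda_{1,0}(g)\Vol(g)\le8\pi$. Yang and Yau \cite{YY} and Li and Yau \cite{LY} then obtained a bound on every closed surface. Berger \cite{B} asked whether such a bound exists in higher dimensions. After a series of counterexamples on particular manifolds, Colbois and Dodziuk \cite{CD} showed that it fails on every manifold of dimension $n\ge3$.

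There are two ways of trying to recover an inequality. The first is to allow fewer metrics. Bounds do exist in a conformal class \cite{EI,K} and in a K\"ahler class of a projective manifold \cite{BLY,Ko}. Metrics invariant under a compact group $G$ were considered by Abreu and Freitas \cite{AF} and by Colbois, Dryden and El Soufi \cite{CDE}, who showed that the $G$-invariant eigenvalues are unbounded in general, but bounded for embedded spheres of revolution.

The second way is to keep all metrics and to pass from functions to forms, as Tanno \cite{T} proposed in 1983. Gentile and Pagliara \cite{GP} proved that $\lambda_{1,p}\Vol^{2/n}$ is unbounded when $2\le p\le n-2$, and Colbois and El Soufi \cite{CE} showed that this happens in every conformal class. Guerini \cite{Gu} and Jammes \cite{J} went on to prescribe the volume together with finitely many eigenvalues on forms, leaving aside those which come from functions. To the best of our knowledge, Tanno's question has remained open for $p=1$, and dually for $p=n-1$; see \cite{AT} for a recent account.

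The degree one is special. The differential of an eigenfunction is an eigenform, so that
\begin{equation}\label{onezero}
\lambda_{1,1}(g)\le\lambda_{1,0}(g).
\end{equation}
Hence $\lambda_{1,1}\Vol^{2/n}$ is bounded on surfaces and in each conformal class, and it is a natural candidate for a version of Hersch's inequality valid for all metrics. To make it large, one has to raise the spectra of functions and of coexact $1$-forms together. The long cylinders used in \cite{GP} cannot do this, since they carry functions of small energy.

\subsection{Large eigenvalues in all degrees}

Let
$$
\lambda(g)=\min_{0\le p\le n}\lambda_{1,p}(g)
$$
be the first positive eigenvalue of the Laplacian on the space of all forms. An upper bound on $\lambda\Vol^{2/n}$ is the weakest positive answer which the questions of Berger and Tanno could have. Our main result says that even this bound fails.

\begin{thm}\label{main}
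Let $M$ be a closed connected manifold of dimension $n\ge3$. If $M$ is orientable, or if $n=3$, then
$$
\sup\{\lambda(g)\Vol(g)^{2/n}\}=\infty,
$$
where $g$ ranges over the smooth Riemannian metrics on $M$. If $M$ is nonorientable and $n\ge4$, the same holds with $\min_{0\le p\le n-2}\lambda_{1,p}(g)$ in place of $\lambda(g)$.
\end{thm}

With \eqref{onezero} and the bounds for surfaces, this answers Tanno's question on $1$-forms for every manifold.

\begin{cor}
On a closed connected manifold of dimension $n\ge2$, the functional $\lambda_{1,1}\Vol^{2/n}$ is bounded above if and only if $n=2$.
\end{cor}

\begin{rem}
For an isoperimetric ($L^1$) notion of expansion, Zung \cite{Z} constructed $3$-manifolds which are expanders in all degrees, and showed that such manifolds must have a large amount of torsion in their homology. The $L^2$ expansion in Theorem \ref{main} needs no topology: it takes place on $S^3$. We do not control the local geometry of our metrics.
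\end{rem}

\subsection{$G$-invariant metrics in dimension three}

Theorem \ref{main} is proved by induction on the dimension, and the main work is in dimension three. There we can also impose symmetries. We say that a group acts on a $3$-manifold \emph{without reflections} if no element other than the identity fixes a surface pointwise. Free actions and orientation-preserving actions of finite groups have this property.

\begin{thm}\label{three}
Let $M$ be a closed connected $3$-manifold, and let $G$ be a finite group of diffeomorphisms of $M$ acting without reflections. There is a constant $c>0$, depending only on $|G|$, such that $M$ carries $G$-invariant metrics $g$ of arbitrarily large volume with $\lambda(g)\ge c$.
\end{thm}

The eigenforms are not required to be $G$-invariant. For functions, the existence of such metrics was asked about in \cite[Remark 3.1]{CDE}; see \cite{Ce} for certain actions on spheres and Lie groups.

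Let us describe the construction. We take $m$ unit cubes and join each ordered pair by a wire of length $1$ and cross-section $1/(4m)$. The resulting flat handlebody $U$ has volume at least $m$ and a uniform spectral gap on functions. We embed $U$ in $M$ and shrink its complement conformally, as is done for a neighborhood of an orbit in \cite{CDE}.

In the limit, the spectrum on coexact $1$-forms is governed by the \emph{helicity} $\int\alpha\wedge d\alpha$ of the $2$-forms $d\alpha$ supported in $U$. Up to a bounded term, the helicity is a quadratic form in the fluxes through the wires. Its matrix has about $m^2$ rows and depends on how the wires are linked. We do not compute this matrix. Instead, we observe that relinking the wires changes its entries by arbitrary integers, without changing the metric of $U$. If the integers are chosen at random, the norm of the matrix becomes $O(m)$. This is exactly compensated by the cross-section of the wires.

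\begin{rem}
Theorem \ref{three} is false for general compact groups. A metric on $S^3$ invariant under the $SO(3)$-action fixing two poles is conformally equivalent to the round metric. Thus $\lambda_{1,0}\Vol^{2/3}$ is bounded on such metrics by \cite{EI}.
\end{rem}

\subsection{Hypersurfaces}

The bounds of \cite{AF,CDE} for spheres of revolution rely on an embedding in the ambient space. In the absence of symmetry, an embedding gives no bound on $\lambda$.

\begin{cor}\label{hyper}
Let $M$ be a closed connected hypersurface of $\R^{n+1}$, with $n\ge3$. There are smooth embeddings of $M$ in $\R^{n+1}$ whose induced metrics $g$ have volume one and arbitrarily large $\lambda(g)$.
\end{cor}

\section{Conformal shrinking outside a domain}

For $0\le p\le n-1$, let $\mu_p(g)$ be the smallest eigenvalue of the Laplacian on coexact $p$-forms, and set $\mu_{-1}=\mu_n=\infty$. By the Hodge decomposition,
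\begin{equation}\label{split}
\lambda_{1,p}(g)=\min\{\mu_{p-1}(g),\mu_p(g)\},
\end{equation}
and (see \cite{D})
\begin{equation}\label{var}
\frac1{\mu_p(g)}=\sup_{\beta}\ \inf_{d\alpha=\beta}\frac{\|\alpha\|_g^2}{\|\beta\|_g^2},
\end{equation}
where $\beta$ ranges over the nonzero exact $(p+1)$-forms. Norms of forms are always $L^2$ norms. If $M$ is oriented, the operator $*d$ gives
\begin{equation}\label{dual}
\mu_p(g)=\mu_{n-1-p}(g).
\end{equation}

By a \emph{domain} we mean a compact connected submanifold $\Omega$ of codimension zero with Lipschitz boundary. Derivatives of $L^2$ forms on $\Omega$ are taken in the sense of distributions in its interior. We define $\mu_p(\Omega)$ as the infimum of $\|d\alpha\|_\Omega^2/\|\alpha\|_\Omega^2$ over the nonzero $L^2$ $p$-forms $\alpha$ which have $d\alpha\in L^2$ and are orthogonal to all closed $L^2$ forms. Thus $\mu_0(\Omega)$ is the first positive Neumann eigenvalue. When $\partial\Omega$ is smooth, $\mu_p(\Omega)$ is the first eigenvalue on coexact $p$-forms for the absolute boundary conditions.

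The next lemma is a one-sided version of convergence theorems of Colin de Verdi\`ere \cite{CV} for functions and of Jammes \cite{J} for forms. We include a proof of the statement that we need.

\begin{lem}\label{shrink}
Let $\Omega$ be a domain in $(M,g_0)$ and let $0\le p<n/2$. If $p\ge1$, assume that $\partial\Omega$ is smooth and that $H^p(\Omega;\R)=0$. Then there are a constant $C_0$ and, for each $\varepsilon\in(0,1)$, a neighborhood $O_\varepsilon$ of $\Omega$ such that
$$
\frac1{\mu_p(\varphi^2g_0)}\le\frac1{\mu_p(\Omega)}+C_0\varepsilon
$$
for every smooth function $\varphi$ satisfying
\begin{equation}\label{phi}
\varepsilon\le\varphi\le1,\qquad\varphi=1\text{ on }\Omega,\qquad\varphi=\varepsilon\text{ outside }O_\varepsilon.
\end{equation}
\end{lem}

\begin{proof}
Norms refer to $g_0$ unless another metric is indicated. There is a bounded linear operator $E$ which extends closed $L^2$ $p$-forms on $\Omega$ to closed $L^2$ forms on $M$. For $p=0$, we extend constants by constants. For $p\ge1$, Hodge theory on a manifold with boundary \cite{S} writes a closed form as $d\eta$, where $\eta\in W^{1,2}(\Omega)$ depends linearly and boundedly on the form. We then apply a Sobolev extension operator to $\eta$.

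Let $\Pi$ be the orthogonal projection onto the closed $p$-forms in $L^2(\Omega)$. For an exact $L^2$ $(p+1)$-form $\beta$ on $M$, let $\alpha_0$ be its coexact primitive, and put
$$
K\beta=\alpha_0-E\,\Pi(\alpha_0|_\Omega).
$$
Then $dK\beta=\beta$. The restriction of $K\beta$ to $\Omega$ is orthogonal to the closed forms, so $\|K\beta\|_\Omega^2\le\|\beta\|^2_\Omega/\mu_p(\Omega)$. The operator $K$ is compact on $L^2$, because $\beta\mapsto\alpha_0$ is. We can therefore choose $O_\varepsilon$ so close to $\Omega$ that
$$
\|K\beta\|^2_{O_\varepsilon\setminus\Omega}\le\varepsilon^{n}\|\beta\|_M^2\qquad\text{for all }\beta.
$$
For $g=\varphi^2g_0$ and $C_0=1+\|K\|^2$, we obtain
$$
\|K\beta\|_g^2=\int_M\varphi^{n-2p}|K\beta|^2\,v_{g_0}\le\frac{\|\beta\|_\Omega^2}{\mu_p(\Omega)}+C_0\,\varepsilon^{n-2p}\|\beta\|_M^2.
$$
On the other hand, $\|\beta\|_g^2=\int_M\varphi^{n-2p-2}|\beta|^2v_{g_0}\ge\|\beta\|_\Omega^2$. The inequality $\varepsilon^{n-2p}\le\varepsilon\,\varphi^{n-2p-2}$ holds for $n-2p\ge2$ because $\varphi\ge\varepsilon$, and for $n-2p=1$ because $\varphi\le1$. The lemma now follows from \eqref{var}.
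\end{proof}

The neighborhood $O_\varepsilon$ may of course be replaced by any smaller one.

\section{Three-manifolds: Proof of Theorem \ref{three}}

We may assume that $M$ is oriented. Otherwise we pass to the orientation cover and to the group of all lifts of elements of $G$. This group acts without reflections. An invariant metric on the cover descends to $M$, and in doing so the volume is halved and $\lambda$ does not decrease.

For $\gamma\in G$, let $\sgn\gamma$ be $1$ or $-1$ according as $\gamma$ preserves or reverses the orientation. Let $M_0$ be the set of points with trivial stabilizer. Its complement is a finite union of compact submanifolds of dimension at most one. Hence $M_0$ is open and connected, and $M_0/G$ is a $3$-manifold.

In this section, $C$ denotes absolute constants. We fix a smooth function $\chi:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$.

\subsection{Geometry of the construction}

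Let $\Gamma=G\times\Z/l\Z$ with $l\ge2$, and extend $\sgn$ to $\Gamma$ through the first factor. Set
$$
m=|\Gamma|,\qquad a=\frac1{4m}.
$$
Choose pairwise disjoint closed squares $S_i\subset(0,1)^2$ of area $a$, indexed by $i\in\Gamma$. They fit in distinct cells of a square grid with $\lceil\sqrt m\,\rceil$ rows.

For each $i\in\Gamma$, take a copy $Q_i$ of the cube $[0,1]^2\times[0,1]$. Let $\mathcal E$ be the set of ordered pairs $e=(i,j)$ of distinct elements of $\Gamma$. For each such pair, take a \emph{wire}
$$
T_e=S_e\times[0,1],\qquad S_e=S_{i^{-1}j},
$$
with coordinates $(x,t)$. Glue $(x,0)\in T_e$ to $(x,1)\in Q_i$, and glue $(x,1)\in T_e$ to $(\rho_ex,0)\in Q_j$. Here $\rho_e$ is the identity if $\sgn(i^{-1}j)=1$. Otherwise it is a reflection of the square $S_e$ onto itself, depending only on $i^{-1}j$. The wires leaving the top face of a cube use distinct squares, and so do the wires arriving at its bottom face.

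Call the resulting space $U$. It is a domain in a flat $3$-manifold $U^+$, obtained by thickening the cubes and the wires slightly, and
$$
\Vol(U)\ge m.
$$
We give $Q_i$ the standard orientation multiplied by $\sgn i$. By the choice of $\rho_e$, these orientations extend to $U^+$. The group $G$ acts freely and isometrically by left multiplication on the indices, and $\gamma$ multiplies the orientation by $\sgn\gamma$.

An \emph{admissible embedding} is a smooth, equivariant, orientation-preserving embedding $\iota$ of an invariant neighborhood of $U$ into $M_0$. Admissible embeddings exist. First embed the cubes equivariantly and disjointly. Then take one wire in each orbit, and join its two end squares by an arc in $M_0$ outside the cubes. By general position in $M_0/G$, we can make these arcs and all their translates embedded and disjoint. Finally, thicken the arcs to tubes, which can be attached at both ends since $U^+$ is oriented.

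Let $Z$ be the Hilbert space of $L^2$ $2$-forms on $U$ whose extension by zero to $U^+$ is closed. The \emph{flux} of $\beta\in Z$ through the wire $T_e$ is
$$
z_e(\beta)=\int_{T_e}dt\wedge\beta,
$$
where $T_e$ is oriented by its coordinates. We write $z(\beta)=(z_e(\beta))\in\R^{\mathcal E}$ and $Z_0=\ker z$. Each wire has volume $a$, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{flux}
|z(\beta)|^2\le a\|\beta\|_U^2.
\end{equation}

\subsection{Estimates which do not depend on the embedding}

\begin{lem}\label{poincare}
We have $\mu_0(U)\ge1/C$.
\end{lem}

\begin{proof}
Let $f$ be smooth on $U$, let $f_i$ be its mean on $Q_i$, and let $\bar f$ be the average of the $m$ numbers $f_i$. The Poincar\'e inequality on the unit cube gives
\begin{equation}\label{cube}
\sum_i\int_{Q_i}|f-f_i|^2\le C\int_U|df|^2.
\end{equation}
For $e=(i,j)$, prolong $T_e$ through $Q_i$ and $Q_j$ to a column $P_e$, isometric to $S_e\times[-1,2]$. Put $I(x)=\int_{-1}^2|\partial_tf(x,t)|^2dt$. For $(x,t)\in T_e$ we have
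\begin{align*}
|f_i-f_j|^2&\le3|f(x,t-1)-f_i|^2+3|f(x,t+1)-f_j|^2+6I(x),\\
|f(x,t)-f_i|^2&\le2|f(x,t-1)-f_i|^2+2I(x).
\end{align*}
Integrate over $T_e$ and sum over $e$. A point of $U$ lies in at most two columns, so \eqref{cube} yields
$$
a\sum_{i\ne j}|f_i-f_j|^2+\sum_{e=(i,j)}\int_{T_e}|f-f_i|^2\le C\int_U|df|^2.
$$
The first term equals $2am\sum_i|f_i-\bar f|^2=\frac12\sum_i|f_i-\bar f|^2$. A cube together with the wires leaving it has volume at most $5/4$. Using \eqref{cube} again, we conclude that $\int_U|f-\bar f|^2\le C\int_U|df|^2$.
\end{proof}

The first part of the next lemma is proved by patching local primitives, in the manner of McGowan \cite{Mc}.

\begin{lem}\label{primitive}
\begin{enumerate}
\item Every $\beta\in Z$ has a primitive $\alpha$ on $U$ with $\|\alpha\|_U\le C\|\beta\|_U$.
\item If $\beta'\in Z_0$ and $\theta$ is a closed $L^2$ $1$-form on $U$, then $\int_U\theta\wedge\beta'=0$.
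\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $V_i$ be the union of $Q_i$ and of all the wires which touch it. We identify $V_i$ with a subset of the box $B=[0,1]^2\times[-1,2]$, preserving the flat metric. The form $\beta|_{V_i}$, extended by zero, is closed in the interior of $B$. On a fixed bounded convex domain, closed $L^2$ forms have primitives of controlled $L^2$ norm \cite{IL}. So there is a primitive $\alpha_i$ with $\|\alpha_i\|_B\le C\|\beta\|_{V_i}$.

On the wire $T_e$, with $e=(i,j)$, write $\alpha_j-\alpha_i=df_e$, where $f_e$ has mean zero. The first positive Neumann eigenvalue of $T_e$ is $\pi^2$, so $\|f_e\|_{T_e}\le\|\alpha_j-\alpha_i\|_{T_e}$. Define
$$
\alpha=\alpha_i\ \text{ on }Q_i,\qquad\alpha=\alpha_i+d(\chi(t)f_e)\ \text{ on }T_e.
$$
This form equals $\alpha_i$ near one end of $T_e$ and $\alpha_j$ near the other. Hence $d\alpha=\beta$. Moreover $\|\alpha\|_U^2\le C\sum_i\|\alpha_i\|_B^2\le C\|\beta\|_U^2$, since each point lies in at most two of the sets $V_i$.

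(2) Choose a primitive $h_i$ of $\theta$ on each cube. For $e=(i,j)$, the function $h_i$ extends to a primitive on $Q_i\cup T_e$. On the square $T_e\cap Q_j$, its trace differs from that of $h_j$ by a constant. Subtracting a multiple of $t$ on each wire, we get a function $h\in W^{1,2}(U)$ and constants $c_e$ with
$$
\theta=dh+\sum_ec_e\mathbf 1_{T_e}\,dt.
$$
The boundary of $U$ is Lipschitz, so $h$ extends to a compactly supported function in $W^{1,2}(U^+)$. Thus $\int_Udh\wedge\beta'=0$ by the definition of $Z$. The other terms contribute $\pm c_ez_e(\beta')=0$.
\end{proof}

For exact $L^2$ $2$-forms $\beta=d\alpha$ and $\beta'$ on $M$, set
$$
\Hel(\beta,\beta')=\int_M\alpha\wedge\beta',\qquad\Hel(\beta)=\Hel(\beta,\beta).
$$
By Stokes' theorem, this bilinear form is symmetric and does not depend on the choice of $\alpha$. The number $\Hel(\beta)$ is the helicity of $\beta$; see \cite[Ch.~III]{AK}. It involves no metric.

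Given an admissible embedding $\iota$, let $Z_\iota$ be the closed subspace of those $\beta\in Z$ for which $\iota_*\beta$, extended by zero, is exact on $M$. Let $\Hel_\iota$ be the form induced by $\Hel$ on $Z_\iota$. The space $Z_\iota$ is $G$-invariant, and
\begin{equation}\label{equiv}
\Hel_\iota(\gamma^*\beta)=\sgn\gamma\cdot\Hel_\iota(\beta).
\end{equation}
Lemma \ref{primitive}(2) and Poincar\'e duality show that $Z_0\subset Z_\iota$. They also allow us to compute $\Hel_\iota(\beta,\beta')$, for $\beta'\in Z_0$, with any $L^2$ primitive of $\beta$ defined on $U$ alone. Taking the one given by Lemma \ref{primitive}(1), we obtain, for every admissible $\iota$,
\begin{equation}\label{mixed}
|\Hel_\iota(\beta,\beta')|\le C\|\beta\|_U\|\beta'\|_U\qquad(\beta\in Z_\iota,\ \beta'\in Z_0).
\end{equation}

\subsection{Choice of the embedding}

It remains to bound the helicity on a complement of $Z_0$. We use the classical fact that a full twist changes the helicity by the square of the flux; see \cite{CP} for general formulas of this type.

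\begin{lem}\label{twist}
Let $\iota$ be admissible, and let $N$ be a symmetric integer matrix indexed by $\mathcal E$. There is an admissible embedding $\iota'$ such that $Z_{\iota'}=Z_\iota$ and, for all $\beta\in Z_\iota$,
$$
\Hel_{\iota'}(\beta)=\Hel_\iota(\beta)+\sum_{\gamma\in G}\sgn\gamma\,\big\langle Nz(\gamma^*\beta),z(\gamma^*\beta)\big\rangle.
$$
\end{lem}

\begin{proof}
We identify $U$ with $\iota(U)$.

\smallskip
\noindent\textbf{Step 1.}
Let $D\subset M_0$ be a smoothly embedded closed disk with $\partial D\cap U=\emptyset$, whose translates under $G$ are pairwise disjoint. Thicken $D$ to a cylinder $Y=D\times[0,1]\subset M_0$ with disjoint translates, whose side $\Sigma=\partial D\times[0,1]$ misses $U$. Let $(r,\vartheta,s)$ be positively oriented cylindrical coordinates on a neighborhood of $Y$. For $k\in\Z$, define a diffeomorphism $\tau$ of $M\setminus\Sigma$ by
$$
\tau(r,\vartheta,s)=(r,\vartheta+2\pi k\chi(s),s)\ \text{ in }Y,\qquad\tau=\mathrm{id}\ \text{ outside }Y.
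$$

Let $\beta\in Z_\iota$, and let $\alpha$ be a $W^{1,2}$ primitive of $\beta$ on $M$. This primitive is closed near $\Sigma$. Denote its period along $\partial D$ by $z_D=z_D(\beta)$; this is the flux of $\beta$ through $D$. After adding an exact form to $\alpha$, we may assume that $\alpha=\frac{z_D}{2\pi}d\vartheta$ near $\Sigma$. Put
$$
\alpha'=\tau_*\alpha+kz_D\chi'(s)\,ds\ \text{ in }Y,\qquad\alpha'=\alpha\ \text{ outside }Y.
$$
The first expression equals $\alpha$ near the whole boundary of $Y$. Hence $\alpha'$ is a primitive of $\tau_*\beta$ on $M$. By Stokes' theorem, the integral of $\tau_*\beta$ over almost every slice $D\times\{s\}$ is $z_D$. Therefore
$$
\Hel(\tau_*\beta)=\Hel(\beta)+kz_D\int_Y\chi'(s)\,ds\wedge\tau_*\beta=\Hel(\beta)+kz_D^2.
$$

Now compose $\iota$ with all the maps $\gamma\tau\gamma^{-1}$, $\gamma\in G$, which have disjoint supports. We get an admissible embedding $\iota'$ with $Z_\iota\subset Z_{\iota'}$. Equality holds because the twists can be undone. The coordinates transported to $\gamma Y$ have orientation $\sgn\gamma$, so
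\begin{equation}\label{onetwist}
\Hel_{\iota'}(\beta)=\Hel_\iota(\beta)+k\sum_{\gamma\in G}\sgn\gamma\;z_D(\gamma^*\beta)^2.
\end{equation}

\noindent\textbf{Step 2.}
If $D$ is a slightly enlarged cross-section of the wire $T_e$, then $z_D=\pm z_e$. Given $e\ne e'$, take such cross-sections at $t=1/3$ in $T_e$ and at $t=2/3$ in $T_{e'}$. All their translates are disjoint. The union of $U$ and of these translates collapses onto a graph, so its complement in $M_0$ is connected. Join the boundaries of the two disks by an arc in this complement. By general position, we may assume that the arc is embedded and has disjoint translates. The two disks and a thin band along the arc form a disk $D$ as in Step 1, with $z_D=\pm z_e\pm z_{e'}$.

These disks exist for every admissible embedding, so we can apply \eqref{onetwist} repeatedly. We apply it once for each pair $\{e,e'\}$, with $k=\pm N_{ee'}$, to produce the off-diagonal entries of $N$. We then apply it once for each wire to adjust the diagonal entries.
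\end{proof}

The following lemma combines randomized rounding with the standard estimate for the norm of a random matrix \cite[Ch.~4]{V}.

\begin{lem}\label{round}
For every real symmetric $R\times R$ matrix $A$, there is a symmetric integer matrix $N$ such that the operator norm of $A+N$ is at most $4\sqrt R$.
\end{lem}

\begin{proof}
For $u\le v$, let $b_{uv}\in[0,1)$ be the fractional part of $A_{uv}$. Choose independently $X_{uv}=b_{uv}$ with probability $1-b_{uv}$, and $X_{uv}=b_{uv}-1$ with probability $b_{uv}$. Set $X_{vu}=X_{uv}$. Then $X-A$ is an integer matrix, and each entry of $X$ has mean zero and lies in an interval of length one.

For a unit vector $y$ we have $\sum_uy_u^4+4\sum_{u<v}y_u^2y_v^2\le2$. Hoeffding's inequality therefore gives
$$
\mathbb P\big(|\langle Xy,y\rangle|>2\sqrt R\,\big)\le2e^{-4R}.
$$
The unit sphere of $\R^R$ has a $\frac14$-net with at most $9^R$ points, and $\|X\|$ is at most twice the maximum of $|\langle Xy,y\rangle|$ on such a net. Since $2\cdot9^Re^{-4R}<1$, we have $\|X\|\le4\sqrt R$ with positive probability.
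\end{proof}

\begin{prop}\label{helicity}
There are a constant $L$, depending only on $|G|$, and an admissible embedding $\iota$ such that
$$
|\Hel_\iota(\beta)|\le L\|\beta\|_U^2\qquad\text{for all }\beta\in Z_\iota.
$$
\end{prop}

\begin{proof}
Start with any admissible embedding $\iota_0$, and let $Z_1$ be the orthogonal complement of $Z_0$ in $Z_{\iota_0}$. This space is $G$-invariant, and $z$ is injective on it. So there is a real symmetric matrix $A$ with $\Hel_{\iota_0}(\beta)=|G|\,\langle Az(\beta),z(\beta)\rangle$ for $\beta\in Z_1$. By \eqref{equiv},
$$
\Hel_{\iota_0}(\beta)=\sum_{\gamma\in G}\sgn\gamma\,\big\langle Az(\gamma^*\beta),z(\gamma^*\beta)\big\rangle\qquad(\beta\in Z_1).
$$
There are fewer than $m^2$ wires, so Lemma \ref{round} provides $N$ with $\|A+N\|\le4m$. Let $\iota$ be the embedding obtained from $\iota_0$ and $N$ by Lemma \ref{twist}. Then $Z_\iota=Z_0\oplus Z_1$, and the formula above holds for $\Hel_\iota$ with $A+N$ in place of $A$. By \eqref{flux},
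$$
|\Hel_\iota(\beta_1)|\le|G|\cdot4m\cdot a\|\beta_1\|_U^2=|G|\,\|\beta_1\|_U^2\qquad(\beta_1\in Z_1).
$$
For $\beta=\beta_0+\beta_1\in Z_0\oplus Z_1$, we have $\Hel_\iota(\beta)=\Hel_\iota(\beta_1)+\Hel_\iota(\beta+\beta_1,\beta_0)$. The last term is bounded by \eqref{mixed}, and we can take $L=|G|+2C$.
\end{proof}

\subsection{Proof of Theorem \ref{three}}

Fix $l$, and identify $U$ with its image under the embedding $\iota$ of Proposition \ref{helicity}. Extend the flat metric of $U$ to a smooth $G$-invariant metric $g_0$ on $M$. Apply Lemma \ref{shrink} with $\Omega=U$ and $p=0$, taking for $O_\varepsilon$ an invariant set contained in the $\varepsilon$-neighborhood of $U$. Choose $G$-invariant functions $\varphi_\varepsilon$ satisfying \eqref{phi}, and put $g_\varepsilon=\varphi_\varepsilon^2g_0$. Then $\Vol(g_\varepsilon)\ge m$. By \eqref{dual} and Lemma \ref{poincare}, for small $\varepsilon$,
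\begin{equation}\label{functions}
\mu_2(g_\varepsilon)=\mu_0(g_\varepsilon)\ge\frac1{2C}.
\end{equation}

We claim that, for small $\varepsilon$,
\begin{equation}\label{oneforms}
\mu_1(g_\varepsilon)\ge(L+1)^{-2}.
\end{equation}
On coexact $1$-forms, the Laplacian is the square of the self-adjoint operator $*d$. If the claim fails, there are therefore a sequence $\varepsilon\to0$ and nonzero forms $\alpha_\varepsilon$ with
$$
*_{g_\varepsilon}d\alpha_\varepsilon=\nu_\varepsilon\alpha_\varepsilon,\qquad0<|\nu_\varepsilon|<(L+1)^{-1}.
$$
Normalize $\beta_\varepsilon=d\alpha_\varepsilon$ so that
$$
\|\beta_\varepsilon\|_{g_\varepsilon}^2=\int_M\varphi_\varepsilon^{-1}|\beta_\varepsilon|^2_{g_0}\,v_{g_0}=1.
$$
Then $|\Hel(\beta_\varepsilon)|=|\nu_\varepsilon|^{-1}>L+1$.

Since $\varphi_\varepsilon\le1$, a subsequence of $\beta_\varepsilon$ converges weakly in $L^2(M,g_0)$ to an exact form $\beta$ of norm at most one. The integral of $|\beta_\varepsilon|_{g_0}^2$ outside $O_\varepsilon$ is at most $\varepsilon$. Hence $\beta$ vanishes outside $U$, that is, $\beta\in Z_\iota$. The primitives of $\beta_\varepsilon$ which are coexact for $g_0$ converge strongly in $L^2$, so $\Hel(\beta_\varepsilon)\to\Hel(\beta)$. Thus $|\Hel_\iota(\beta)|\ge L+1$, which contradicts Proposition \ref{helicity}.

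By \eqref{split}, \eqref{functions} and \eqref{oneforms}, for small $\varepsilon$ the eigenvalue $\lambda(g_\varepsilon)$ is bounded below by a positive constant depending only on $|G|$. As $m=l|G|$ is arbitrarily large, the theorem follows. \qed

\section{Higher dimensions: Proofs of Theorem \ref{main} and Corollary \ref{hyper}}

\subsection{Proof of Theorem \ref{main}}

The case $n=3$ is Theorem \ref{three} for the trivial group. Let $n\ge4$, and assume the theorem for $S^{n-1}$. Given $V>0$, we can then find, after scaling, a metric $h$ on $S^{n-1}$ with
$$
\lambda(h)=1,\qquad\Vol(h)\ge V.
$$
Let $\Omega=S^{n-1}\times[0,1]$, with the product metric $h+dt^2$. By separation of variables, every eigenvalue of the Laplacian on forms of $\Omega$, for the absolute boundary conditions, is the sum of an eigenvalue of $(S^{n-1},h)$ on forms and of a number $k^2\pi^2$ with $k\in\Z$. Hence $\mu_p(\Omega)\ge1$ for all $p$. Moreover, $H^p(\Omega;\R)=0$ for $0<p<n/2$.

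Embed $\Omega$ as a spherical shell in a coordinate ball of $M$, and extend its metric to a smooth metric $g_0$ on $M$. Apply Lemma \ref{shrink} in all degrees $p<n/2$, with a small $\varepsilon$ and a common neighborhood $O_\varepsilon$. We obtain a metric $g$ with $\Vol(g)\ge V$ and
\begin{equation}\label{half}
\mu_p(g)\ge\frac12
\end{equation}
for $0\le p<n/2$. If $M$ is orientable, \eqref{dual} extends \eqref{half} to $0\le p\le n-1$. Then $\lambda(g)\Vol(g)^{2/n}\ge V^{2/n}/2$, and $V$ is arbitrary. This completes the induction for orientable manifolds.

Suppose that $M$ is nonorientable. The operator $*d$ now identifies the spectrum on coexact $p$-forms with the spectrum on coexact $(n-1-p)$-forms with values in the orientation line bundle. This bundle is flat, and it is trivial near $\Omega$. In positive degrees, the extension $E$ in the proof of Lemma \ref{shrink} can be taken with support near $\Omega$. The lemma therefore holds, with the same proof, for such twisted forms of degree $q$ with $0<q<n/2$. Taking $q=n-1-p$, we can arrange that \eqref{half} also holds for $n/2\le p\le n-2$. By \eqref{split}, $\lambda_{1,p}(g)\ge1/2$ for $0\le p\le n-2$. \qed

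\subsection{Proof of Corollary \ref{hyper}}

We follow the argument used for functions in \cite{CDE2}. The hypersurface $M$ is orientable, so Theorem \ref{main} gives a metric $g$ of volume one with $\lambda(g)$ as large as we like. After a homothety, the given embedding strictly decreases $g$-lengths. By the Nash--Kuiper theorem \cite{Ku}, the manifold $(M,g)$ then has a $C^1$ isometric embedding in $\R^{n+1}$. Smooth embeddings which are $C^1$-close to this one induce metrics which are $C^0$-close to $g$. The volume and, by \eqref{var}, the numbers $\mu_p$ are continuous in the $C^0$ topology. A final homothety restores volume one. \qed

\begin{rem}
The induction step takes place in a ball, and so it does not give the analogue of Theorem \ref{three} for $n\ge4$. For the same reason, it does not cover the degrees $n-1$ and $n$ on nonorientable manifolds of dimension $n\ge4$. We leave open whether $\lambda\Vol^{2/n}$ is unbounded on the $G$-invariant metrics for every action of a finite group in dimension at least three.
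\end{rem}

\end{document}
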